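\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Self-similar blow-up for pure and combined power-type nonlinear
Schr\"odinger equations with the Sobolev critical exponent in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $d\ge3$, the focusing Schr\"odinger equation with the Sobolev critical exponent has infinitely many smooth radial self-similar blow-up profiles. Each of them describes the singularity of a solution in $H^1(\R^d)$, and this remains true when an arbitrary subcritical power is added to the equation. The kinetic energy of these solutions diverges logarithmically, with an explicit constant. The profiles occur at a sequence of large frequencies and are detected by an exponentially small quantity. No computer assistance is used.
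\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is concerned with the formation of singularities for
\begin{equation}\label{nls}
i\partial_t\psi+\Delta\psi+\mu|\psi|^{p-1}\psi+|\psi|^{\frac4{d-2}}\psi=0
\quad\mbox{in $\R^d\times\R$},
\end{equation}
where $d\ge3$, $\mu\in\R$ and $1<p<\frac{d+2}{d-2}$. The case $\mu=0$ is the energy-critical equation, and $\mu=1$ is the combined power-type equation of \cite{AIK,AIKN1,AIKN3}. For each $\sigma>0$ the flow conserves the action
\[
\mathcal S_\sigma(\psi):=\frac\sigma2\|\psi\|_{L^2}^2+\frac12\|\nabla\psi\|_{L^2}^2
-\frac{\mu}{p+1}\|\psi\|_{L^{p+1}}^{p+1}-\frac1{2^*}\|\psi\|_{L^{2^*}}^{2^*},
\qquad 2^*:=\frac{2d}{d-2}.
\]

Akahori, Ibrahim and Kikuchi \cite{AIK} proved linear instability and nondegeneracy of ground states of large frequency, with a view to classifying the dynamics of \eqref{nls}. Such classifications (see \cite{AIKN1,AIKN3,KM}) decide whether a solution scatters, stays near a ground state, or blows up. The last alternative is obtained from a virial inequality, which does not say what the singularity looks like. The expected answer, which goes back to Zakharov (see \cite{SS}), is a self-similar collapse. Our aim is to prove that this collapse occurs.

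We put
\[
a:=\frac{d-2}2,\qquad \Lambda:=a+x\cdot\nabla,\qquad \lambda(t):=\sqrt{-2t}\quad(t<0).
\]
The function
\begin{equation}\label{ss}
\psi_Q(t,x):=\lambda^{-a-i\omega}Q(x/\lambda)
\end{equation}
solves \eqref{nls} with $\mu=0$ if and only if
\begin{equation}\label{prof}
\omega Q-\Delta Q-i\Lambda Q-|Q|^{\frac4{d-2}}Q=0\quad\mbox{in $\R^d$}.
\end{equation}
A radial solution of \eqref{prof} generally has a tail oscillating like $e^{-i|x|^2/2}$, and the problem is to choose $\omega$ and $Q(0)$ so that this tail is absent. Let $S^\nu$ be the set of smooth functions with $|\partial^\alpha f|\le C_\alpha(1+|x|)^{\nu-|\alpha|}$ for all $\alpha$. By a \emph{profile of frequency $\omega$} we mean a smooth, radial, nowhere vanishing solution of \eqref{prof} such that
\begin{equation}\label{adm}
\frac{\Lambda Q+i\omega Q}{Q}\in S^{-2}.
\end{equation}
For a profile, $|x|^{a+i\omega}Q(x)$ has a limit $c_Q\ne0$ as $|x|\to\infty$.

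Earlier work is summarized in the following remark.

\begin{remark}\rm
(i) For a pure power slightly above the mass-critical one, profiles were constructed by Kopell and Landman \cite{KL} (cubic equation, with the dimension a real parameter close to $2$) and by Bahri, Martel and Rapha\"el \cite{BMR}. Stable blow-up in that regime is due to Merle, Rapha\"el and Szeftel \cite{MRS}.
\\
(ii) Computer-assisted proofs were given by Donninger and Sch\"orkhuber \cite{DS} for the cubic equation in $\R^3$, and by Dahne and Figueras \cite{DF} for that equation and the quintic one in $\R^2$. The passage from a profile to finite-energy blow-up was studied by Li \cite{Li}. All the results in (i) and (ii) are energy-subcritical.
\\
(iii) Numerical computations suggest that there are infinitely many profiles \cite{BCR,PS}, and that self-similar collapse persists at the Sobolev exponent \cite{YRZ}. At this exponent, singularities of other kinds are known in $\R^3$: blow-up on a sphere \cite{RS}, and concentration of the Talenti function \cite{Sch}.
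\end{remark}

We do not know of an earlier proof that a profile exists at the Sobolev exponent, in any dimension, or that infinitely many exist for any fixed power and dimension. Our first result gives both.

\begin{theorem}\label{thm1}
Assume $d\ge3$. There is a constant $\ell>0$, defined in \eqref{star} below, such that for every sufficiently large integer $n$, equation \eqref{prof} has a profile $Q_n$ of frequency
\[
\omega_n=\frac{\pi n}{\ell}+O(\log n).
\]
Moreover, $|c_{Q_n}|^{\frac4{d-2}}=\frac d{d-2}(a^2+\omega_n^2)$.
\end{theorem}

This contrasts with the heat equation, whose bounded backward self-similar profiles at the Sobolev exponent are all constant \cite{GK}.

Theorem \ref{thm1} is proved in Section \ref{sec3}. Since the energy is scale invariant, \eqref{prof} has a first integral, and it reduces to a real second order equation with the small parameter $1/\omega$. We construct one solution that is regular at the origin and one that does not oscillate at infinity. Their difference is exponentially small. We determine its direction in the phase plane by continuing both solutions to a complex turning point, where the first Painlev\'e equation appears. This direction stays in a fixed sector as $\omega\to\infty$, whereas the curve of all regular solutions rotates. Hence they line up infinitely often.

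Several of these ideas come from elsewhere. Integral identities for profiles are used in \cite{BCR,SS}. Matching at complex singularities is the method of Kruskal and Segur \cite{KS}. Alfimov, Medvedeva and Pelinovsky \cite{AMP} proposed, for travelling waves, that singularities off the imaginary axis produce infinite sequences of solutions without tails. The role of the first Painlev\'e equation in the semiclassical focusing Schr\"odinger equation was pointed out in \cite{DGK}.

The function \eqref{ss} belongs neither to $L^2$ nor to $\dot H^1$. Our second result shows that it nevertheless describes blow-up in the energy space, with or without the subcritical term. Fix a smooth radial function $\chi$ which equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$.

\begin{theorem}\label{thm2}
Assume $d\ge3$, $\mu\in\R$ and $1<p<\frac{d+2}{d-2}$, and let $Q$ be a profile of frequency $\omega$. Then there are $t_0<0$ and a radial solution $\psi\in C([t_0,0),H^1(\R^d))$ of \eqref{nls} such that
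\begin{equation}\label{conv}
\psi(t)-\chi\psi_Q(t)\quad\mbox{converges in $H^1(\R^d)$ as $t\uparrow0$},
\end{equation}
and
\begin{equation}\label{rate}
\lim_{t\uparrow0}\frac{\|\nabla\psi(t)\|_{L^2}^2}{\log(1/|t|)}
=\frac12|\mathbb S^{d-1}|\,|c_Q|^2(a^2+\omega^2).
\end{equation}
Given $\sigma>0$, the solution can be chosen so that $\mathcal S_\sigma(\psi)<0$.
\end{theorem}

Theorem \ref{thm2} is proved in Section \ref{sec4}. We build an approximate solution of high order and solve backward from the singular time, in the spirit of Merle \cite{Me}.

\begin{remark}\rm
Ground states have positive action. Thus, for $\mu=1$, every $Q_n$ occurs as the singularity of a solution lying below the ground state. We make no claim about the stability of these singularities, and we do not classify all profiles.
\end{remark}

We use the following further notation.

\noindent\textbullet~$r:=|x|$, $m:=d-1=2a+1$ and $\ve:=1/\omega$. Note that $\frac4{d-2}=\frac2a$.

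\noindent\textbullet~In Sections \ref{sec2} and \ref{sec3}, the constants $C$ and those in $O(\cdot)$ depend only on $d$, except in Lemma \ref{red}, where $\omega$ is fixed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties of the profile equation}\label{sec2}

This section brings \eqref{prof} into the form of a perturbed harmonic oscillator. For a function $Y$ of a variable $u$, write $\dot Y=u\,dY/du$ and
\[
V:=Y+u-1,\qquad F(u,Y):=YV-\frac{1-Y^2}{2a},\qquad \theta:=1-\frac1{2a}.
\]
We consider the equation
\begin{equation}\label{Y}
\ve^2\Big\{\ddot Y-\frac{\theta\dot Y^2+u\dot Y}{V}-\frac a2V\Big\}+VF=0 .
\end{equation}

\begin{lemma}\label{red}
Let $Y$ be a real-valued, real-analytic function on $[0,\infty)$ which satisfies $V>0$ and \eqref{Y} for $u>0$. Assume that $Y(0)=1$, $Y_u(0)=-\frac a{a+1}$, and $|Y|+|Y_u|=O(u^{-1})$ as $u\to\infty$. Then there is a profile $Q$ of frequency $\omega=1/\ve$ with $|c_Q|^{2/a}=\frac{a+1}a(a^2+\omega^2)$.
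\end{lemma}

\begin{proof}
With $X:=-\ve\dot Y/V$, equation \eqref{Y} becomes
\[
\ve\dot X=F+\frac{X^2-a^2\ve^2}{2a},\qquad \ve\dot Y=-XV.
\]
Put $r^2=2\omega u$, $Z:=\omega(X+iY)$ and $N:=\frac{a+1}a(a^2+\omega^2-|Z|^2)$. The two equations are the real and imaginary parts of
\begin{equation}\label{Z}
rZ_r=-Z^2-i(r^2-2\omega)Z+a^2+\omega^2-N .
\end{equation}
Taking the real part of the product with $\overline Z$, we obtain
\begin{equation}\label{N}
rN_r=\frac2aN\Re Z .
\end{equation}
The function $Z$ is analytic in $r^2$, $Z(0)=a+i\omega$, and $Z=O(r^{-2})$ at infinity. Define the smooth radial function
\[
Q(r):=Q(0)\exp\int_0^r\big(Z(s)-a-i\omega\big)\frac{ds}s .
\]
Then $r^2|Q|^{2/a}$ also solves the linear equation \eqref{N}. As $N$ is positive near infinity, we can choose $Q(0)>0$ so that $N=r^2|Q|^{2/a}$. Since $\Lambda Q+i\omega Q=ZQ$ and $r^2\Delta Q/Q=rZ_r+(Z-i\omega)^2-a^2$, equation \eqref{Z} is then \eqref{prof}. The value of $|c_Q|^{2/a}$ is the limit of $N$.

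It remains to check that $Z\in S^{-2}$. In the variable $s=r^2/2$,
\[
Z_s=-i\Big(1-\frac\omega s\Big)Z+\frac1{2s}\Big(\frac{a+1}a|Z|^2-Z^2-\frac{a^2+\omega^2}a\Big).
\]
For each $n$, comparison of coefficients gives $Z_n=\sum_{j=1}^nz_js^{-j}$ which solves this equation up to $O(s^{-n-1})$. The linear term is a rotation, so $\big|\partial_s|Z-Z_n|\big|\le C_n(s^{-2}|Z-Z_n|+s^{-n-1})$. Integration from infinity gives $Z-Z_n=O(s^{-n})$, and the equation gives the same bound for all $s$-derivatives. Since $n$ is arbitrary, \eqref{adm} follows.
\end{proof}

For $\ve=0$, equation \eqref{Y} reduces to the curve $F=0$. We parametrize this curve by $Y=y$, and denote the values of $V$ and $\partial_YF$ on it by $V_0$ and $F_0$:
\begin{equation}\label{slow}
u=\frac{(1-y)(1+my)}{2ay},\qquad V_0=\frac{1-y^2}{2ay},\qquad F_0=\frac{1+my^2}{2ay}.
\end{equation}
We have $du/dy=-F_0/y$, and $u\in[0,\infty)$ corresponds to $y\in(0,1]$. Put $\Omega:=\sqrt{V_0F_0}$, and introduce $\zeta$ by $d\zeta=\Omega\,du/u$, that is,
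\begin{equation}\label{zeta}
\zeta(y):=\frac1{2a}\int_y^1\sqrt{\frac{1+s}{1-s}}\;\frac{(1+ms^2)^{3/2}}{s^2(1+ms)}\,ds .
\end{equation}
We continue $\zeta$ from $(0,1)$ to the quadrant $\Pi:=\{\Re y>0,\ \Im y<0\}$. It is continuous on $\overline\Pi\setminus\{0\}$. Define
\begin{equation}\label{star}
y_*:=-\frac i{\sqrt m},\qquad \zeta_*=\ell+iH:=\zeta(y_*)\quad(\ell,H\in\R),
\end{equation}
\[
\xi:=\zeta-\zeta_*,\qquad\rho:=|\xi|,\qquad
\Sigma:=\{\Re\zeta\ge0,\ 0\le\Im\zeta\le H\}.
\]

\begin{lemma}\label{geom}
We have $\ell>0$ and $H>0$. The inverse $y(\zeta)$ of $\zeta|_{(0,1)}$ extends holomorphically to a neighborhood of $\Sigma\setminus\{\zeta_*\}$. It is bounded on $\Sigma$ and real on both axes, and $y,u,V_0,F_0$ do not vanish on $\Sigma\setminus\{0,\zeta_*\}$. Furthermore:
\\
{\rm(i)} near $0$, the function $1-y$ is even and has a double zero;
\\
{\rm(ii)} near $\zeta_*$, $y-y_*$ is a holomorphic function of $\xi^{2/5}$ with a simple zero;
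\\
{\rm(iii)} $2a\zeta y\to1$ as $\zeta\to\infty$ in $\Sigma$.
\end{lemma}

\begin{proof}
The intervals $(0,1)$ and $(1,\infty)$ are mapped to the positive real and positive imaginary axes. On the side $y=-i\tau$, $\tau>0$, put $\vartheta(\tau):=\arctan m\tau-\arctan\tau\in(0,\frac\pi2)$. By \eqref{zeta},
\[
\arg\frac{d\zeta}{d\tau}=\vartheta-\frac\pi2\quad(\tau<m^{-1/2}),\qquad
\arg\frac{d\zeta}{d\tau}=\vartheta-2\pi\quad(\tau>m^{-1/2}).
\]
Hence $\Im\zeta\ge H$ on this side. Near $y_*$, $\xi$ is $(y-y_*)^{5/2}$ times a nonvanishing holomorphic function. As $y$ turns around $y_*$ in $\Pi$, the limiting argument of $\xi$ decreases from $\vartheta+\frac\pi2$ to $\vartheta-2\pi$. This range contains $[-\pi,0]$. Thus the set
\[
\cU:=\{y\in\Pi:\Im\zeta(y)<H\}
\]
is nonempty, and its part near $y_*$ covers a lower half-disc centered at $\zeta_*$.

At the two ends of $\Pi$ we have
\begin{align*}
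2a\zeta&=y^{-1}+(m-1)\log y+O(1)&&(y\to0),\\
2a\zeta&=i\sqrt m\,\big(y+(1-m^{-1})\log y\big)+O(1)&&(y\to\infty).
\end{align*}
So $\Im\zeta$ is bounded below and tends to $+\infty$ as $y\to\infty$. The minimum principle, in which the single boundary point $0$ may be ignored, gives $\Im\zeta>\min\{0,H\}$ in $\Pi$. Since $\cU\ne\emptyset$, we get $H>0$ and $\Im\zeta>0$ in $\Pi$. The expansions also show that $\cU$ is bounded and that $\Re\zeta\to+\infty$ as $y\to0$ in $\cU$.

On $\cU$ the map $\zeta$ is locally biholomorphic. It sends $\partial\cU\setminus\{0\}$ into the lines $\Im\zeta=0$, $\Im\zeta=H$ and the segment $i[0,H]$. It is therefore proper, hence a finite covering, over each of the half-strips $\{0<\Im\zeta<H,\ \pm\Re\zeta>0\}$. Over the left one the degree is $0$, because $\Re\zeta$ is bounded below on $\cU$. As $\zeta$ is open, $\zeta(\cU)$ lies in the right one. There the degree is $1$: a preimage of a point with large real part has large $\Re(1/y)$, and $\zeta$ is injective in that region because $d\zeta/d(1/y)\to\frac1{2a}$. Thus $\zeta$ maps $\cU$ biholomorphically onto the interior of $\Sigma$. The half-disc at $\zeta_*$ shows that $\ell>0$.

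Let $\zeta_0\in\partial\Sigma\setminus\{0,\zeta_*\}$. A limit point of $y(\zeta)$ as $\zeta\to\zeta_0$ lies in $\overline\Pi\setminus\{0,1,y_*\}$. Near such a point $\zeta(y)$ extends holomorphically with nonzero derivative, so $y(\zeta)$ extends across $\zeta_0$. The remaining claims follow from \eqref{slow} and \eqref{zeta}.
\end{proof}

From now on, $y$ and $u$ are functions of $\zeta$, and a prime denotes $d/d\zeta$. Dividing \eqref{Y} by $\ve^2\Omega^2$, we get
\[
\mathcal A(Y)+\frac{VF}{\ve^2\Omega^2}=0,\qquad
\mathcal A(Y):=Y''+\frac{\Omega'}\Omega Y'-\frac{\theta Y'^2+u'Y'}V-\frac{aV}{2\Omega^2}.
\]
We substitute
\begin{equation}\label{sub}
Y=y+wh,\qquad w:=(1+my^2)(1-y^2)^2,
\end{equation}
so that $V=V_0+wh$, and divide by $w$. The result is
\begin{equation}\label{h}
h''+bh'+ch'^2+\ve^{-2}(h+eh^2)=g,
\end{equation}
where the functions $b,c,e,g$ of $(\zeta,h)$ do not depend on $\ve$:
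\begin{gather*}
b=\frac{\Omega'}\Omega+\frac{2w'}w-\frac{2\theta(y'+w'h)+u'}V,\qquad c=-\frac{\theta w}V,\\
1+eh=\Big(1+\frac{wh}{V_0}\Big)\Big(1+\frac{m\,wh}{2aF_0}\Big),\qquad g=-\frac{\mathcal A(y+wh)}w .
\end{gather*}
In the formula for $g$, the variable $h$ is treated as a constant. Put $b_0:=b(\zeta,0)$, $g_0:=g(\zeta,0)$ and $\beta:=\frac{dw}{dy}(y_*)\ne0$.

\begin{lemma}\label{coef}
There is $h_0>0$ such that $b,c,e,g$ are holomorphic for $\zeta\in\Sigma\setminus\{0,\zeta_*\}$ and $|h|\le h_0$, with the following properties.
\\
{\rm(i)} Near $\zeta=0$, the functions $\zeta b,c,e,g$ are holomorphic and even in $\zeta$, and $\zeta b=d+3$ at $\zeta=0$.
\\
{\rm(ii)} Near $\zeta_*$, the functions $\xi b,c,e,\xi^2g$ are holomorphic in $(\xi^{2/5},h)$. Their values at $\xi=0$ are $1$, $0$, $\frac\beta2$ and $\frac4{25}(\beta^{-1}+h)$, respectively.
\\
{\rm(iii)} As $\zeta\to\infty$, we have $b,\partial_hg=O(\rho^{-2})$, $c,e=O(\rho^{-1})$, and $g_0^{(j)}=O(\rho^{-1-j})$ for $j\le2$.
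\end{lemma}

\begin{proof}
The quotient $w/V_0$ is bounded on $\Sigma$. Hence $V/V_0$ is close to $1$ for small $h$, and holomorphy follows from Lemma \ref{geom}.

(i) The function $\Omega$ is odd with a simple zero, while $u$ and $w$ are even with zeros of orders $2$ and $4$. For constant $h$,
\[
y+wh=1-\frac{au}{a+1}+Y_2u^2+O(u^3),\qquad V=\frac u{a+1}+Y_2u^2+O(u^3)
\]
with some $Y_2=Y_2(h)$. Thus $\zeta b\to1+8-2(a+1-2a\theta)=d+3$. Next,
\[
\Omega^2V\mathcal A(Y)=V\ddot Y-\theta\dot Y^2-u\dot Y-\tfrac a2V^2 .
\]
For $Y=y+wh$, the coefficients of $u^2$ and $u^3$ on the right are
\[
\frac{-a-\theta a^2+a(a+1)-\frac a2}{(a+1)^2}=0,\qquad
\frac{4-a+4a\theta-2(a+1)-a}{a+1}\,Y_2=0 .
\]
Since $\Omega^2Vw$ vanishes exactly like $u^4$, the function $g$ is regular. The claims for $c$ and $e$ are immediate.

(ii) The functions $\Omega\xi^{-1/5}$, $w\xi^{-2/5}$, $F_0\xi^{-2/5}$ and $V$ are holomorphic in $\xi^{2/5}$ and do not vanish. So $\xi b\to\frac15+\frac45$ and $c\to0$. Since $dF_0/dy=m/a$ at $y_*$, we get $e\to\beta/2$. Finally $(\partial_\xi^2+\frac1{5\xi}\partial_\xi)\xi^{2/5}=-\frac4{25}\xi^{-8/5}$, which gives
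\[
\mathcal A(y+wh)=-\frac4{25\xi^2}(y-y_*+wh)+O(\rho^{-6/5}).
\]

(iii) All the coefficients are convergent series in $y$, and $y'=-2ay^2(1+O(y))$. Each of $u,V,F_0,\Omega$ equals $(2ay)^{-1}(1+O(y))$, and $w=1+O(y^2)$. The terms of order $y$ in $\Omega'/\Omega$ and $u'/V$ cancel, so $b=O(y^2)$. Moreover $g=\frac{aV}{2w\Omega^2}+O(y^3)$. The claims follow.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm1}}\label{sec3}

In this section $K$ is a large constant depending only on $d$, and $\ve$ is small depending on $K$. The constants $C$ do not depend on $K$.

\medskip\noindent
{\bf Notation.} We write $h=\ve^2g_0+k$ and $\cE[k]:=(|k|^2+\ve^2|k'|^2)^{1/2}$. We also put
\[
\Sigma_\pm:=\{\zeta\in\Sigma:\ \pm(\Re\zeta-\ell)\ge0,\ \Im\zeta\le H-K\ve\}.
\]

Equation \eqref{h} takes the form
\begin{equation}\label{k}
k''+b_0k'+\ve^{-2}k=\cR[k],
\end{equation}
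\[
\cR[k]:=-\ve^2(g_0''+b_0g_0')-(b-b_0)h'-ch'^2+(g-g_0)-\ve^{-2}eh^2 .
\]
We work in the range
\begin{equation}\label{box}
\rho\ge K\ve,\qquad \cE[k]\le\ve^2\rho^{-2}.
\end{equation}
There $|h|\le C\ve^2(\rho^{-2}+\rho^{-1})\le h_0/2$ and $|h'|\le C\ve\rho^{-2}$. Lemma \ref{coef} and Cauchy's estimate in $h$ show that the derivatives of $\cR$ with respect to $k$ and $k'$ are $O(\rho^{-2})$ and $O(\ve\rho^{-2})$. Also, $b_0g_0'$ is bounded near $0$ because $g_0$ is even. Thus, in the range \eqref{box},
\begin{equation}\label{R}
|\cR[0]|\le C\ve^2(\rho^{-4}+\rho^{-3}),\qquad
|\cR[k_1]-\cR[k_2]|\le C\rho^{-2}\cE[k_1-k_2].
\end{equation}

Near the origin, \eqref{k} reads $k''+\frac{d+3}\zeta k'=f(\zeta,k,k')$ with $f$ holomorphic. For solutions with $k'(0)=0$, this is equivalent to
\[
k'(\zeta)=\zeta\int_0^1s^{d+3}f\big(s\zeta,k(s\zeta),k'(s\zeta)\big)\,ds .
\]
By contraction, each small value of $k(0)$ determines a unique such solution on any short segment issuing from $0$. It extends to an even holomorphic function near $0$, and depends continuously on $k(0)$ and $\ve$. We call these solutions \emph{regular}.

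\begin{lemma}\label{two}
Equation \eqref{k} has holomorphic solutions $k_\pm$ on $\Sigma_\pm$ which satisfy \eqref{box} and are real on the real axis, with $k_-$ regular. For real $\delta$ with $|\delta|\le\ve^3$, the regular solution $k_\delta$ with $k_\delta(0)=k_-(0)+\delta$ exists on $[0,\ell]$ and satisfies \eqref{box}. On the real axis, these solutions and their derivatives depend continuously on $\ve$ and $\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1: the imaginary axis.} For $\zeta=i\tau$, $0\le\tau\le H$, equation \eqref{k} is the real equation
\[
-k_{\tau\tau}-\frac{d+3}\tau k_\tau+\ve^{-2}k=f,\qquad
f:=\cR[k]-\Big(b_0-\frac{d+3}\zeta\Big)k' .
\]
We impose $k_\tau(0)=0$ and $k|_{\tau=H}=0$. This is a radial Dirichlet problem in a ball of $\R^{d+4}$. For a given $f$, the maximum principle yields $|k|\le\ve^2\sup|f|$. Integrating the equation, we then get $|k_\tau/\tau|+|k_{\tau\tau}|\le C\sup|f|$, and by interpolation $\sup\cE[k]\le C\ve^2\sup|f|$.

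By \eqref{R}, $f=O(\ve^2)$ at $k=0$, and $f$ has Lipschitz constant $C/\ve$ with respect to $\cE$. Hence contraction in the ball $\sup\cE[k]\le\ve^3$ gives a real solution $k_-$, continuous in $\ve$. It is regular, and $k_-(0)$ is real.

\emph{Step 2: a neighborhood of infinity.} On $\Sigma\cap\{\Re\zeta\ge L\}$ we solve
\[
k(\zeta)=\ve\int_0^\infty\sin(s/\ve)\,\big(\cR[k]-b_0k'\big)(\zeta+s)\,ds
\]
in the ball $\sup\rho^2\cE[k]\le\ve^2$ of holomorphic functions. By \eqref{R} and $b_0=O(\rho^{-2})$, the right side has norm $O(\ve^3)$ at $k=0$ and Lipschitz constant $C/L$. We fix a large $L=L(d)$. This gives a solution $k_+$ of \eqref{k} with $\cE[k_+]\le C\ve^3\rho^{-2}$. It is real on the real axis and continuous in $\ve$, because the Picard iterates are.

\emph{Step 3: horizontal continuation.} We continue $k_-$ and $k_\delta$ to the right from $\Re\zeta=0$, and $k_+$ to the left from $\Re\zeta=L$, until $\Re\zeta=\ell$. At the starting point, $\cE\le C\ve^3$. Along a horizontal line,
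\begin{equation}\label{en}
\frac12\frac{\partial\,\cE^2}{\partial\Re\zeta}=-\ve^2(\Re b_0)|k'|^2+\ve^2\Re\big(\overline{k'}\,\cR[k]\big).
\end{equation}
In this bounded region, $b_0=\frac{d+3}\zeta+\frac1\xi+O(\rho^{-3/5})$. The first term has nonnegative real part, which is the favorable sign when we move to the right, and it is bounded for $\Re\zeta\ge\ell$. The real part of $1/\xi$ is the horizontal derivative of $\log\rho$, and $\rho$ decreases along our paths. Let $s$ be the arc length. As long as \eqref{box} holds, \eqref{R} and \eqref{en} give
\[
\frac d{ds}(\rho\,\cE)\le C\rho^{-3/5}(\rho\,\cE)+C\ve^3\rho^{-3}.
\]
The integral of $\rho^{-3/5}$ is bounded, and the integral of $\rho^{-3}$ up to the current point is at most $C\rho^{-2}$. Therefore $\cE\le C\ve^3\rho^{-3}\le CK^{-1}\ve^2\rho^{-2}$. For large $K$ this improves \eqref{box}, so the continuation reaches $\Re\zeta=\ell$. By the monodromy theorem, $k_\pm$ are holomorphic on $\Sigma_\pm$.
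\end{proof}

Near $\zeta_*$, both solutions will be described by the first Painlev\'e equation in Boutroux's variables:
\begin{equation}\label{PI}
\eta-\eta_{zz}-\frac{\eta_z}z+\frac{\eta^2}2=-\frac4{25z^2}(1+\eta).
\end{equation}
The next lemma expresses the classical fact that its Stokes constant is not zero. We include a short proof.

\begin{lemma}\label{stokes}
Equation \eqref{PI} has no solution which is holomorphic and $O(|z|^{-2})$ in a half-plane $\Re z>K$.
\end{lemma}

\begin{proof}
If $\eta$ is such a solution, then $G:=-z^{1/2}\eta$ satisfies
\[
G-G_{zz}=\frac9{100}z^{-2}G+\frac12z^{-1/2}G^2+\frac4{25}z^{-3/2}.
\]
Since $G=O(|z|^{-3/2})$, it is the Laplace transform of a continuous function $\phi$ on $[0,\infty)$ of at most exponential growth. With $*$ denoting convolution on $[0,s]$,
\[
(1-s^2)\phi=\frac9{100}\,s*\phi+\frac1{2\sqrt\pi}\,s^{-1/2}*\phi*\phi+\frac8{25\sqrt\pi}\,s^{1/2}.
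\]
The function $\Im\phi$ solves a homogeneous linear Volterra equation on $[0,1)$, so it vanishes there. Also $\phi>0$ for small $s>0$. Let $s_0$ be the first zero of $\phi$ in $(0,1)$, or $s_0=1$ if there is none. At $s_0$ the left side is zero and the right side is positive, which is a contradiction.
\end{proof}

For a solution $k$ which is real on the real axis, we record its Cauchy data at $\ell$, relative to $k_-$, by the complex number
\[
\Gamma[k]:=(k-k_-)(\ell)+i\ve\,(k-k_-)'(\ell).
\]

\begin{lemma}\label{gap}
There is $\Theta\in\mathbb C\setminus\{0\}$ such that, for all small $\ve$,
\[
\big|\ve^{-1/2}e^{H/\ve}\,\Gamma[k_+]-\Theta\big|\le\tfrac12|\Theta| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the limit near $\zeta_*$.} Let $h_\pm=\ve^2g_0+k_\pm$ and
\[
\eta_\pm^\ve(z):=\beta h_\pm(\zeta_*-i\ve z).
\]
As $\ve\to0$, the domains of these functions exhaust the quadrants $\{\Re z\ge K,\ \pm\Im z\ge0\}$. By \eqref{box}, $|\eta^\ve_\pm|+|\partial_z\eta^\ve_\pm|\le C|z|^{-2}$ for $\ve|z|\le1$, and \eqref{h} bounds the second derivatives. Hence subsequences converge in $C^1$ on compact subsets of the closed quadrants. By Lemma \ref{coef}(ii), the limits $\eta_\pm$ solve \eqref{PI}, and they obey the same bound.

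Suppose that two solutions obey this bound in the same quadrant, and let $G$ be their difference multiplied by $z^{1/2}$. Then $G_{zz}-G=O(|z|^{-2})G$, and $G,G_z\to0$ along vertical half-lines. On such a line this is a harmonic oscillator with an integrable perturbation, so $G=0$. Thus the limits $\eta_\pm$ are unique, and convergence holds as $\ve\to0$ without passing to a subsequence.

The Cauchy data of $\eta_+$ and $\eta_-$ at $z=K$ are different. Otherwise the two functions would agree on $[K,\infty)$ and join to a solution excluded by Lemma \ref{stokes}.

\emph{Step 2: the vertical segment.} For $\zeta=\ell+i\tau$ with $0\le\tau\le\tau_1:=H-K\ve$, put
\[
D:=(k_+-k_-)\exp\Big(\frac12\int_\ell^\zeta b_0\Big),\qquad D_\pm:=D\pm i\ve D' .
\]
By \eqref{k}, \eqref{R} and $|b_0'|+|b_0|^2\le C\rho^{-2}$, we have $D''+\ve^{-2}D=O(\rho^{-2})\cE[D]$. Hence the functions $E_\pm(\tau):=e^{-\tau/\ve}D_\pm(\ell+i\tau)$ satisfy
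\[
|\partial_\tau E_+|+\Big|\partial_\tau E_-+\frac2\ve E_-\Big|\le C\ve\rho^{-2}\big(|E_+|+|E_-|\big).
\]
We have $\int_0^{\tau_1}\ve\rho^{-2}d\tau\le1/K$. Moreover $|E_-(0)|=|E_+(0)|$, because $D$ and $D'$ are real at $\ell$. For $K$ large and $\ve$ small, Gronwall's inequality gives
\begin{equation}\label{vert}
|E_+(\tau_1)-E_+(0)|+|E_-(\tau_1)|\le\tfrac14|E_+(0)| .
\end{equation}
We now fix $K$.

The exponential factor in $D$ equals $\xi^{1/2}$ times a function with a nonzero limit at $\zeta_*$. By Step 1, the numbers $\ve^{-1/2}D_\pm(\ell+i\tau_1)$ converge, and their limits are not both zero. By \eqref{vert}, $|D_-|\le|D_+|$ at this point. Consequently $\ve^{-1/2}e^{H/\ve}E_+(\tau_1)$ has a limit $\Theta\ne0$. Finally, \eqref{vert} gives $|E_+(0)/E_+(\tau_1)-1|\le\frac13$, and $E_+(0)=(1+O(\ve))\Gamma[k_+]$.
\end{proof}

While the argument of $\Gamma[k_+]$ stays bounded, that of $\Gamma[k_\delta]$ does not.

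\begin{lemma}\label{rot}
For $0<|\delta|\le\ve^3$ we have $\Gamma[k_\delta]\ne0$, and there is a logarithm, continuous in $(\delta,\ve)$, such that
\[
\log\frac{\Gamma[k_\delta]}\delta=-\frac{i\ell}\ve+O\Big(\log\frac1\ve\Big).
\]
\end{lemma}

\begin{proof}
The real function $D:=k_\delta-k_-$ satisfies $D''+b_0D'+\ve^{-2}D=O(\cE[D])$ on $[0,\ell]$, with $D(0)=\delta$ and $D'(0)=0$. As in \eqref{en}, $\cE[D]\le C|\delta|$. Integrating the equation from $0$, we get $|D'|\le C\ve^{-2}\zeta|\delta|$. Hence $P:=D+i\ve D'$ satisfies $|P(c_0\ve)/\delta-1|\le\frac12$ for a small $c_0=c_0(d)>0$. On $[c_0\ve,\ell]$ we have $|P|=\cE[D]$ and
\[
|P'+i\ve^{-1}P|\le C\zeta^{-1}|P| .
\]
So $P$ does not vanish, and the claim follows by integrating $P'/P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For a large constant $A$ and a large integer $n$, consider the rectangle
\[
\frac H2\le s\le2H,\qquad\Big|\omega-\frac{\pi n}\ell\Big|\le A\log n,
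\]
and put $\ve=1/\omega$ and $\delta=(-1)^ne^{-s\omega}$. By Lemmas \ref{gap} and \ref{rot}, we can write $\Gamma[k_\delta]/\Gamma[k_+]=e^{M}$ with a continuous function
\[
M(s,\omega)=(H-s)\omega+i(\pi n-\ell\omega)+O(\log\omega).
\]
The real part of $M$ has opposite signs on the sides $s=H/2$ and $s=2H$. If $A$ is large, the imaginary part has opposite signs on the other two sides. By the Poincar\'e--Miranda theorem, $M$ vanishes at some point $(s_n,\omega_n)$.

For these parameters, the real solutions $k_\delta$ and $k_+$ have the same Cauchy data at $\ell$. They join to a regular solution on $[0,\infty)$ which satisfies \eqref{box}. Define $Y$ by \eqref{sub}. It is even in $\zeta$ near $0$, so it is analytic in $u$ on $[0,\infty)$. Since $w=O(u^2)$, we have $Y(0)=1$ and $Y_u(0)=-\frac a{a+1}$. Since $h$ is small, $V>0$ for $u>0$. Finally, \eqref{box} and Lemma \ref{coef}(iii) give $|Y|+|Y_u|=O(u^{-1})$ at infinity. Lemma \ref{red} now provides the profile $Q_n$.
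\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm2}}\label{sec4}

In this section the profile $Q$ is fixed, and constants may depend on $d,p,\mu$ and $Q$. By \eqref{adm}, $\nabla Q/Q\in S^{-1}$, and $|Q|^s\in S^{-as}$ for every real $s$.

\medskip\noindent
{\bf Notation.} We put $\gamma:=2-a(p-1)\in(0,2)$ and $R:=\min\{1,(|x|^2+\lambda^2)^{1/2}\}$. We denote by $\cP^\nu$ the set of finite sums
\[
\lambda^\nu\sum_{j\ge0}(\log\lambda)^j\phi_j(x/\lambda),\qquad
\mbox{$\phi_j$ radial},\quad\phi_j\in\bigcap_{\delta>0}S^{\nu+\delta}.
\]

Inserting $\psi=\psi_Qe^\Phi$ in the left side of \eqref{nls} gives $\psi\,\cT(\Phi)$, where
\begin{align*}
\cT(\Phi):={}&i\partial_t\Phi+\Delta\Phi+2\frac{\nabla\psi_Q}{\psi_Q}\cdot\nabla\Phi+\nabla\Phi\cdot\nabla\Phi\\
&+|\psi_Q|^{\frac2a}\big(e^{\frac2a\Re\Phi}-1\big)+\mu|\psi_Q|^{p-1}e^{(p-1)\Re\Phi}.
\end{align*}
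Here $|\psi_Q|^{2/a}\in\cP^{-2}$ and $|\psi_Q|^{p-1}\in\cP^{\gamma-2}$. We first invert the real-linear operator
\[
\mathcal L\Phi:=i\partial_t\Phi+\Delta\Phi+2\frac{\nabla\psi_Q}{\psi_Q}\cdot\nabla\Phi+\frac2a|\psi_Q|^{\frac2a}\Re\Phi .
\]
No nondegeneracy of $Q$ is needed, because logarithms are allowed.

\begin{lemma}\label{lin}
For every $\nu_0\in\R$ and $f\in\cP^{\nu_0-2}$, there is $\Phi\in\cP^{\nu_0}$ with $\mathcal L\Phi=f$.
\end{lemma}

\begin{proof}
We treat $\Phi$ and $\overline\Phi$ as independent unknowns $\Phi_\pm$. If they solve the resulting complex-linear system with right side $(f,\overline f)$, then $\frac12(\Phi_++\overline{\Phi_-})$ solves the original equation. For $\nu\in\mathbb C$, this system sends $\lambda^\nu\phi(x/\lambda)$ to $\lambda^{\nu-2}(L_\nu\phi)(x/\lambda)$, where
\begin{gather*}
(L_\nu\phi)_\pm=\pm i(r\partial_r-\nu)\phi_\pm+(B\phi)_\pm,\\
(B\phi)_\pm:=\Delta\phi_\pm+2q_\pm\partial_r\phi_\pm+\frac1a|Q|^{\frac2a}(\phi_++\phi_-),
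\qquad q_+=\overline{q_-}=\frac{\partial_rQ}Q .
\end{gather*}

\emph{Step 1: solutions on $r\ge1$.} Let $\kappa<\Re\nu$ and $\varphi\in S^\kappa$. The operator $\varphi\mapsto-r^\nu\int_r^\infty s^{-\nu-1}\varphi(s)\,ds$ inverts $r\partial_r-\nu$ on $S^\kappa$, and $B$ lowers the order by two. Iterating $j$ times, we solve $L_\nu\phi=\varphi$ up to an error in $S^{\kappa-2j}$.

In the variable $s=r^2/2$, the homogeneous system reads
\[
\partial_s^2\phi_\pm\pm i\partial_s\phi_\pm=O(s^{-1})(|\phi|+|\partial_s\phi|).
\]
The left side has a bounded propagator. Hence the full propagator between $s$ and $s'>s$, in either direction, is bounded by $C(s'/s)^C$, locally uniformly in $\nu$. For large $j$, the error can therefore be removed by integrating from infinity. The resulting solution does not depend on $j$, since no nonzero homogeneous solution decays faster than a fixed power. The correction and any given number of its derivatives decay as fast as we wish if $j$ is large. So the solution belongs to $S^\kappa$, and it is holomorphic in $\nu$.

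We apply this to $\varphi=-B(r^\nu\mathbf e)$, $\mathbf e\in\mathbb C^2$. This gives a two-dimensional family of solutions of $L_\nu\phi=0$ with $\phi-r^\nu\mathbf e\in S^{\Re\nu-2}$, entire in $\nu$.

\emph{Step 2: matching.} The solutions which are smooth at the origin are parametrized by $\phi(0)\in\mathbb C^2$, and are also entire in $\nu$. Let $\mathcal D(\nu)$ be the determinant of the Cauchy data at $r=1$ of the four basic homogeneous solutions. If $\nu$ is real and $\mathcal D(\nu)=0$, there is a nonzero global solution $\phi\in S^\nu$. Then $v:=(Q\phi_+,\overline Q\phi_-)$ satisfies
\[
\big|\pm i(\Lambda-\nu)v_\pm+\Delta v_\pm\big|\le C|v|
\]
with $C$ independent of $\nu$. For very negative $\nu$, we multiply by $\overline{v_\pm}$, integrate and take imaginary parts. This gives $|\nu+1|\,\|v\|_{L^2}^2\le C\|v\|_{L^2}^2$, which is impossible. So the entire function $\mathcal D$ is not identically zero.

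Consequently, for radial $\varphi\in S^{\nu_0-1}$, the equation $L_\nu\phi_\nu=\varphi$ has a global solution $\phi_\nu\in S^{\Re\nu}$ which is meromorphic in $\nu$ near $\nu_0$. The integral
\[
\frac{j!}{2\pi i}\oint\frac{\lambda^\nu\phi_\nu(x/\lambda)}{(\nu-\nu_0)^{j+1}}\,d\nu
\]
over an arbitrarily small circle around $\nu_0$ belongs to $\cP^{\nu_0}$. It solves the system with right side $\lambda^{\nu_0-2}(\log\lambda)^j\varphi(x/\lambda)$.
\end{proof}

\begin{lemma}\label{app}
For every integer $J\ge2$, there is a radial function $\Phi$ such that, for $-\frac12\le t<0$,
\begin{gather}
|\cT(\Phi)|+R|\nabla\cT(\Phi)|\le C_J|t|^JR^2,\label{err}\\
|\Phi+(1-\chi)r|+R|\nabla\Phi|\le C_JR^{\gamma/2}.\label{size}
\end{gather}
For $x\ne0$, both $\Phi$ and $\nabla\Phi$ have limits as $t\uparrow0$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $J$ and on the order of differentiation.

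\emph{Step 1: vanishing at the singular point.} In $\cT$, replace $\mu$ by $\tau\mu$ and $\Phi$ by $\sum_{k\ge1}\tau^k\Phi_k$, and expand in $\tau$. The coefficient of $\tau^k$ is $\mathcal L\Phi_k-f_k$, where $f_k$ involves only the $\Phi_j$ with $j<k$. If these satisfy $\Phi_j\in\cP^{j\gamma}$, then $f_k\in\cP^{k\gamma-2}$. So Lemma \ref{lin} gives, inductively, $\Phi_k\in\cP^{k\gamma}$ with $\mathcal L\Phi_k=f_k$. This equation shows that $\partial_t\Phi_k\in\cP^{k\gamma-2}$.

An element $f$ of $\cP^\nu$ satisfies $|\partial_x^\alpha f|\le C_\delta\lambda^{-\delta}R^{\nu-|\alpha|}$ for $r,\lambda\le2$ and every small $\delta>0$. We claim that
\begin{equation}\label{Phik}
|\partial_x^\alpha\Phi_k|\le C_{k,\delta}R^{k\gamma-\delta-|\alpha|}\qquad(r,\lambda\le2).
\end{equation}
This is clear for $r\le\lambda$. For $\lambda<r$, it follows by integrating $\partial_t\partial_x^\alpha\Phi_k$ from the time at which $\lambda=r$. By the equation for $\Phi_k$, the functions $\partial_t\partial_x^\alpha\Phi_k$ are then locally bounded away from $x=0$, uniformly as $t\uparrow0$.

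Choose $n$ with $n\gamma\ge2J+4$, and set
\begin{equation}\label{Phi0}
\Phi^{(0)}:=\chi\sum_{k=1}^n\Phi_k-(1-\chi)r,\qquad
\|f(t)\|_l:=\max_{|\alpha|\le l}\sup_xR^{|\alpha|-l}|\partial_x^\alpha f(t,x)| .
\end{equation}
Taylor's formula and \eqref{Phik} give $\|\cT(\Phi^{(0)})\|_{2J+2}\le C$. For $r\ge1$, this only asserts that the derivatives are bounded.

\emph{Step 2: vanishing at the singular time.} Define
\[
\Phi^{(j+1)}:=\Phi^{(j)}+i\int_0^t\cT(\Phi^{(j)})\,dt'\qquad(0\le j<J).
\]
Suppose that $\|\cT(\Phi^{(j)})\|_l\le C|t|^j$ with $l=2(J-j)+2$. Since $R$ is nonincreasing in $t$, we get $\|\Phi^{(j+1)}-\Phi^{(j)}\|_l\le C|t|^{j+1}$. The time derivative of this increment cancels $\cT(\Phi^{(j)})$. In the remaining terms, the increment is differentiated twice, or differentiated once and multiplied by a coefficient of size $R^{-1}$, or multiplied by a coefficient of size $R^{-2}$. Each derivative of a coefficient costs a factor $R^{-1}$. Hence $\|\cT(\Phi^{(j+1)})\|_{l-2}\le C|t|^{j+1}$.

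The function $\Phi:=\Phi^{(J)}$ therefore satisfies \eqref{err} and
\begin{equation}\label{close}
\|\Phi-\Phi^{(0)}\|_2\le C|t| .
\end{equation}
Together with Step 1, this gives the other claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Psi:=\psi_Qe^\Phi$ with $\Phi$ from Lemma \ref{app}; the integer $J$ will be chosen below. By \eqref{size}, $|\Psi|\le C_Jr^{-a}e^{-r}$ and $|\nabla\Psi|\le C_JR^{-1}|\Psi|$. So \eqref{err} gives $\|\Psi\cT(\Phi)\|_{H^1}\le C_J|t|^J$. If $|t|$ is small depending on $J$, then
\begin{equation}\label{unif}
|\Psi|^{2/a}\le C|t|^{-1},\qquad|\nabla\Psi|\le C|t|^{-1/2}|\Psi|
\end{equation}
with $C$ \emph{independent of $J$}. Indeed, where $C_JR^{\gamma/2}\le1$, this follows from \eqref{size} and the same bounds for $\psi_Q$. Elsewhere $|\Psi|$ and $|\nabla\Psi|/|\Psi|$ are bounded uniformly in $t$.

Put $\mathcal N(z):=\mu|z|^{p-1}z+|z|^{2/a}z$ and $G(v):=\mathcal N(\Psi+v)-\mathcal N(\Psi)$. The function $\psi=\Psi+v$ solves \eqref{nls} if
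\begin{equation}\label{duh}
v(t)=i\int_0^te^{i(t-t')\Delta}\big(G(v)+\Psi\cT(\Phi)\big)\,dt' .
\end{equation}
By distinguishing the cases $|v|\le|\Psi|/2$ and $|v|>|\Psi|/2$, we see that
\[
|D\mathcal N(\Psi+v)-D\mathcal N(\Psi)|\le C\big(1+|\Psi|^{2/a}+|v|^{2/a}\big)\frac{|v|}{|\Psi|}.
\]
With \eqref{unif}, this yields
\begin{align*}
|G(v_1)-G(v_2)|&\le C\big(|t|^{-1}+|v_1|^{2/a}+|v_2|^{2/a}\big)|v_1-v_2|,\\
|\nabla G(v)|&\le C\big(|t|^{-1}+|v|^{2/a}\big)\big(|\nabla v|+|t|^{-1/2}|v|\big).
\end{align*}

Let $\|\cdot\|_{St(t)}$ be the norm of $L^\infty L^2\cap L^2L^{2^*}$ on the time interval $[t,0)$. It controls the norm of $L^{2(d+2)/d}_{t,x}$, and $\|\nabla v\|_{St(t)}$ controls the norm of $v$ in $L_{t,x}^{2(d+2)/(d-2)}$. By the Strichartz estimates \cite{KT}, the Duhamel operator maps $L^1L^2+L_{t,x}^{2(d+2)/(d+4)}$ boundedly into $St(t)$. Consider the radial functions $v$ with
\[
\|v\|_{St(t)}\le|t|^J,\qquad\|\nabla v\|_{St(t)}\le|t|^{J-\frac12}\qquad(t_0\le t<0).
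\]
They form a complete metric space for the distance $\sup_t|t|^{-J}\|v_1-v_2\|_{St(t)}$.

We estimate the terms with the coefficient $|t|^{-1}$ in $L^1L^2$, where integration in time gains a factor $C/J$. We estimate the terms with the coefficient $|v|^{2/a}$ in $L_{t,x}^{2(d+2)/(d+4)}$ by H\"older's inequality, using a dyadic decomposition in time for $|t|^{-1/2}v$. The right side of \eqref{duh} then obeys the two bounds above multiplied by
\[
\frac CJ+C_J\big(|t_0|^{2/a}+|t_0|\big),
\]
and the same number bounds its Lipschitz constant. We take $J$ large and then $|t_0|$ small. The fixed point $v$ is continuous with values in $H^1$, and $\|v(t)\|_{H^1}\le C|t|$.

By \eqref{size}, the function $\Psi-\chi\psi_Q$ and its gradient are dominated by $C_J(1+r^{-a-1+\gamma/2})e^{-r}$, which lies in $L^2(\R^d)$. They converge pointwise for $x\ne0$, so \eqref{conv} follows by dominated convergence. Since $|\nabla Q|^2=|c_Q|^2(a^2+\omega^2)r^{-d}(1+O(r^{-2}))$ at infinity,
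\[
\|\nabla(\chi\psi_Q)\|_{L^2}^2=|\mathbb S^{d-1}|\,|c_Q|^2(a^2+\omega^2)\log\frac1\lambda+O(1).
\]
This proves \eqref{rate}.

Finally, let $\chi_1\ge0$ be a nonzero smooth radial function supported in $3<r<4$, and let $A>0$. The construction works in the same way if $\log(1+A\chi_1)$ is added to $\Phi^{(0)}$ in \eqref{Phi0}, with $C_J$ and $t_0$ now depending on $A$. By \eqref{close}, $\psi-\psi_Qe^{\Phi^{(0)}}=O(|t|)$ in $H^1$, while the $H^1$ norms grow at most logarithmically. Conservation of the action gives
\[
\mathcal S_\sigma(\psi)=\lim_{t\uparrow0}\mathcal S_\sigma\big(\psi_Qe^{\Phi^{(0)}}\big).
\]
Only the integral over $3<r<4$ depends on $A$. There the limit function is $1+A\chi_1$ times a fixed smooth function without zeros. As $A\to\infty$, the critical term dominates and $\mathcal S_\sigma(\psi)\to-\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
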